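# POISSON STRUCTURES ON COMPACT KÄHLER VARIETIES: THE LOCUS OF LEAST RANK

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

A *Poisson structure* on a complex variety $X$ is a Lie bracket on $\mathcal O_X$ satisfying the Leibniz rule. If $X$ is smooth, it is given by a bivector $\pi\in H^0(X,\wedge^2\mathcal T_X)$, and its *rank* at a point is that of $\pi^\sharp:\Omega^1_X\to\mathcal T_X$. A *zero* is a point where all brackets vanish. A *Poisson subvariety* is an irreducible closed analytic subset to which the local Hamiltonian vector fields are tangent.

Druel [D] proved that a Poisson structure with finitely many zeros on a smooth projective threefold has no zero. He showed that the threefold is then abelian, or a flat $\mathbb P^1$-bundle over an abelian surface, or a free quotient of the product of a curve with a symplectic surface. Touzet [T] extended the classification to regular structures of corank one on compact Kähler manifolds; see also [LPT].

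Generalizing a conjecture of Bondal, Beauville [Be] conjectured that for $2j<\dim X$ the locus where the rank is at most $2j$ is empty or has dimension at least $2j+1$. For Fano manifolds, Bondal's conjecture is proved in dimensions 3, 4 and 5 in [Po], [GP] and [DPPT3]. Our main result settles the first nonempty stratum on every compact Kähler manifold, and does so inside each Poisson subvariety.

**Theorem 0.1.** *Let $\pi$ be a Poisson structure on a compact connected Kähler manifold $X$. Let $2k$ be its least rank and $D$ the locus where this rank is attained. Let $Z\subset X$ be a Poisson subvariety.*

*Then either $Z$ is a compact symplectic leaf of dimension $2k$, or $\dim(Z\cap D)\ge 2k+1$. In particular, $\dim D\ge2k+1$ unless $\pi$ is symplectic.*

The bound is optimal. A general structure $\sum\lambda_{ij}x_ix_j\partial_i\wedge\partial_j$ on $\mathbb P^m$ vanishes exactly on the coordinate lines, and one may take its product with a symplectic manifold. For $k=0$ we obtain:

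**Corollary 0.2.** *On a compact connected Kähler manifold of positive dimension, a Poisson structure with finitely many zeros has no zero.*

In rank two, smoothness can be dropped too. This extends Druel's classification to singular threefolds, where isolated zeros do occur.

**Theorem 0.3.** *Let $X$ be a normal compact Kähler variety with a Poisson structure $\pi$ of generic rank 2 having finitely many zeros.*

*(1) We have $H^2(X,\mathcal O_X)\ne0$.*

*(2) If $X$ has rational singularities, there is a holomorphic 2-form $\eta$ on a resolution with $\langle\pi,\eta\rangle=1$. Thus $\pi$ has no zero on $X_{\rm reg}$.*

*(3) If $X$ is a projective klt threefold, it has a finite cover, étale over $X_{\rm reg}$, which is one of the smooth threefolds of Druel's list.*

We do not prove Beauville's conjecture for the strata above the lowest one.

In §1 we split off a symplectic summand and pass to a minimal counterexample. In §2 we exclude rank at least 4 by a modification of the Kähler–Ricci flow. In §3 we treat rank 2. There we follow the alternative between compact leaves and flat tangent bundle, established for regular foliations on projective manifolds in [DPPT2]. Theorem 0.3 is proved in §4.

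## §1 Properties

Until §4, $(X,\omega)$ is a compact connected Kähler manifold of dimension $N$. Contraction with a holomorphic bivector $\tau$ is written $\iota_\tau$; it commutes with $\bar\partial$. The first lemma uses the method of [DPPT1, §2].

**Lemma 1.1.** *There are decompositions $\mathcal T_X=\mathcal A\oplus\mathcal B$ and $\pi=\pi_{\mathcal A}+\tau$ such that:*

*(1) locally they come from a product of Poisson manifolds whose first factor is symplectic;*

*(2) the $(0,2)$-form $\alpha=\iota_\tau(\omega^2)$ is $\bar\partial$-exact.*

*Proof.* For $\eta\in H^0(X,\Omega^2_X)$, the endomorphism $\theta=\pi^\sharp\eta^\flat$ has constant characteristic polynomial. So $\mathcal A=\operatorname{im}\theta^N$ and $\mathcal B=\ker\theta^N$ are complementary subbundles. Since $\theta\pi^\sharp=\pi^\sharp\theta^t$, we have $\pi=\pi_{\mathcal A}+\tau\in\wedge^2\mathcal A\oplus\wedge^2\mathcal B$, with $\pi_{\mathcal A}$ nondegenerate. Its inverse $\eta_{\mathcal A}$ is a holomorphic 2-form, hence closed. By the theorem of Frejlich and Mărcuț proved in [DPPT1, §2.2], both subbundles are then integrable, and $\pi_{\mathcal A}$, $\tau$ are commuting Poisson structures. This gives (1).

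Choose $\eta$ so that the rank $2a$ of $\mathcal A$ is maximal. Then $\langle\tau,\eta'\rangle=0$ for every holomorphic 2-form $\eta'$. Otherwise, adding the $\wedge^2\mathcal B^*$-component of $\eta'$ to $\eta_{\mathcal A}$ would increase the rank. The harmonic $(0,2)$-forms are the $\bar\eta'$, and the pointwise inner product of $\alpha$ with $\bar\eta'$ is a multiple of $\langle\tau,\eta'\rangle$. This gives (2). ∎

**Proposition 1.2.** *Let $Z$ be a Poisson subvariety on which $\tau$ is not identically zero. Then the set $S$ of zeros of $\tau$ in $Z$ has dimension at least $2a+1$.*

This implies Theorem 0.1. Taking $Z=X$ shows that $\tau$ has a zero, so $a=k$ and $D=\{\tau=0\}$. Moreover, a Poisson subvariety contained in $D$ is a union of leaves of $\mathcal A$.

We prove the proposition by contradiction in §§2–3. Let $Z$ be a counterexample of minimal dimension. Then $S$ is a finite, possibly empty, union of compact leaves of $\mathcal A$. The components of the singular locus of $Z$, and of the locus where the rank of $\tau|_Z$ drops, are Poisson subvarieties. By minimality they lie in $S$. So $Z\setminus S$ is smooth, and $\tau$ has constant rank $2r\ge2$ on it.

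Projection along $\mathcal B$ defines a holomorphic retraction $V\to S$ from a neighbourhood $V$ of $S$ in $X$.

**Lemma 1.3.** *After shrinking $V$, there are a smooth function $\varrho$ on $V$, comparable to the squared distance to $S$, and a smooth $(0,1)$-form $\beta$ on $X$ with $\bar\partial\beta=\alpha$, such that on the fibres of $V\to S$*
$$\omega=i\partial\bar\partial\varrho,\qquad \beta=\iota_\tau(-i\partial\varrho\wedge\omega).$$

*Proof.* Take a local potential of $\omega$. On each fibre, subtract the pluriharmonic terms of its second order Taylor polynomial at the point of $S$. A partition of unity on $S$ gives $\varrho$.

For any primitive $\beta$ of $\alpha$, the form $\beta-\iota_\tau(-i\partial\varrho\wedge\omega)$ is $\bar\partial$-closed on the fibres. By the Dolbeault lemma with parameters, it equals $\bar\partial f$ on the fibres, for a smooth function $f$ near $S$. Cut off $f$ and replace $\beta$ by $\beta-\bar\partial f$. ∎

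## §2 Case where $\tau$ has rank at least 4

We first construct Kähler metrics for which $\tau$ is uniformly small. Repeated indices are summed. For a positive Hermitian matrix $g$ and a skew matrix $\tau$, put
$$G(g,\tau)=\min_M\Big\{M^{i\bar j}g_{i\bar j}-\tfrac12\log\det\begin{pmatrix}M&\tau\\ \tau^*&\bar M\end{pmatrix}\Big\}-N,$$
where $M$ ranges over the Hermitian matrices making the block matrix positive definite. The function minimized is proper with positive definite Hessian. So the minimizer, still written $M$, is unique and smooth in $(g,\tau)$, and $\partial G/\partial g_{i\bar j}=M^{i\bar j}$.

**Lemma 2.1.** *(1) $G$ is concave in $g$ and convex in $\tau$.*

*(2) $G(A^*g,\tau)=G(g,A_*\tau)+\log|\det A|^2$ for $A\in GL_N(\mathbb C)$.*

*(3) Put $H=G-\log\det g$. Let $s_j$ be the singular values of $\tau$ for $g$, and $s$ the largest. In a unitary frame putting $\tau$ in normal form, $M$ is diagonal, with entries $m_j$, and*
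$$\max(1,s_j)\le m_j\le 1+H,\qquad 0\le H\le Ns.$$

*Proof.* The function minimized is affine in $g$ and jointly convex in $(M,\tau)$, which gives (1). Replacing $M$ by $AMA^*$ gives (2).

For $g=1$ and $\tau$ in normal form, the diagonal matrix with $m_j\geq1$ and $m_j^2-m_j=s_j^2$ is a critical point. Hence $H=\sum(m_j-1-\frac12\log m_j)$. Now $s_j\le m_j\le s_j+1$, and each nonzero $s_j$ occurs at least twice. This gives (3). ∎

By (2), $H$ is a function on $X$ for each metric. Consider the flow
$$\partial_t\omega_t=i\partial\bar\partial G=-\operatorname{Ric}\omega_t+i\partial\bar\partial H,\qquad\omega_0=\omega .$$
Put $P=M^{i\bar j}\partial_i\partial_{\bar j}$ and $\Box=\partial_t-P$. Let $Q\ge0$ be the complex Hessian of $G$ in the variable $\tau$. At the centre of normal coordinates for $\omega_t$, the Kähler symmetries give
$$\Box g_{k\bar l}=Q(\partial_k\tau,\partial_l\tau).\tag{2.1}$$
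Thus $\Box\log\det g\ge0$. Since $\Box G=0$, we get
$$\Box H\le0.\tag{2.2}$$

Fix $t_0>0$ such that $\hat\omega_t=\omega-t\operatorname{Ric}\omega\ge\omega/2$ on $[0,2t_0]$. It does not depend on $\tau$.

**Lemma 2.2.** *The flow has a smooth solution on $[0,2t_0)$.*

*Proof.* We argue as for the Kähler–Ricci flow [TZ]. With $\omega_t=\hat\omega_t+i\partial\bar\partial\varphi$, the equation is
$$\partial_t\varphi=u:=\log(\omega_t^N/\omega^N)+H.$$
It is parabolic, so it suffices to give a priori estimates. In this proof the constants may depend on $\tau$.

By (2.2), $H$ and the $m_j$ are bounded. Since $G$ increases with $g$, the maximum principle bounds $\varphi$. Writing $M\cdot\theta=M^{i\bar j}\theta_{i\bar j}$, we have
$$\Box\varphi=u-\textstyle\sum m_j+M\cdot\hat\omega_t,\qquad \Box u=-M\cdot\operatorname{Ric}\omega .$$
For $A$ large, $\Box(u-A\varphi)\le-Au+C$, so $u\le C$.

Let $w=\operatorname{tr}_{\omega_t}\omega$. At the centre of normal coordinates, (2.1) gives
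$$\Box\log w\le-P\log\textstyle\sum_k|\partial_k|^2_\omega\le C\,M\cdot\omega,$$
because the curvature of $\omega$ is bounded. Also $M\cdot\omega\ge w$ and $-u\le N\log w$. Hence, for $A$ large,
$$\Box(\log w-A\varphi)\le-w+AN\log w+C,$$
so $w\le C$. Together with $\omega_t^N\le e^u\omega^N$, this makes $\omega_t$ uniformly equivalent to $\omega$.

The equation is now concave and uniformly parabolic, with $\varphi$, $\partial_t\varphi$ and $\Delta\varphi$ bounded. The Evans–Krylov theorem, in the form of [Ch, Theorem 5.1], gives a $C^{2,\alpha}$ bound. The Schauder estimates do the rest. ∎

The Jacobi identity enters in the next lemma.

**Lemma 2.3.** *There are smooth $(0,1)$-forms $\beta_t$, with $\beta_0$ a fixed constant multiple of $\beta$, such that $\Box|\beta_t|^2_{\omega_t}\le-s^3/2$.*

*Proof.* Normalize $\beta_0$ so that
$$\partial_{\bar j}\beta_{\bar k}-\partial_{\bar k}\beta_{\bar j}=\tau^{pq}g_{p\bar j}g_{q\bar k}.\tag{2.3}$$
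Let $v^k=\partial_j\tau^{jk}+\tau^{jk}\partial_jG$ be the divergence of $\tau$ for the volume form $e^G$. Evolve $\beta_t$ by
$$\partial_t\beta_{\bar k}=g_{q\bar k}v^q+\partial_{\bar k}\big(M^{i\bar j}\partial_i\beta_{\bar j}\big).$$
To solve this, write $\beta_t=\beta_0+\int_0^tv^\flat+\bar\partial f_t$; it suffices to solve a linear scalar parabolic equation for $f_t$. Since $\partial_{\bar j}v^q=\tau^{pq}\partial_tg_{p\bar j}$, equation (2.3) is preserved.

Work at the centre of normal coordinates. For fixed $k$, the field $\tau^{jk}\partial_j$ is Hamiltonian, so its flow preserves $\tau$. Differentiating Lemma 2.1(2) along this flow gives $v^k=M^{i\bar j}\partial_i\tau^{jk}$. Put $c_{ij}=\partial_i\beta_{\bar j}$. Then (2.3) yields
$$\Box\beta_{\bar k}=c_{ij}\,\partial_{\bar k}M^{i\bar j}.$$
Put $\nu=\beta_{\bar k}\partial_k\tau$ and $M'=\partial_{\bar z}M(1,\tau+z\nu)|_{z=0}$. Using (2.1),
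$$\Box|\beta_t|^2=-\Big[Q(\nu,\nu)-2\operatorname{Re}\big(c_{ij}M'^{\,i\bar j}\big)+M^{i\bar j}c_{ik}\bar c_{jk}\Big]-M^{i\bar j}\,\partial_{\bar j}\beta_{\bar k}\,\overline{\partial_{\bar i}\beta_{\bar k}}.$$

We claim that the bracket is nonnegative. Let $(g_z)_{i\bar j}=(\delta_{ik}-zc_{ik})\overline{(\delta_{jk}-zc_{jk})}$. By Lemma 2.1(2) and convexity in $\tau$, the function $G(g_z,\tau+z\nu)$ is subharmonic near $z=0$. Its derivative $\partial_z\partial_{\bar z}$ at $0$ is the bracket plus a second derivative of $G$ in $g$. The latter is nonpositive by concavity, which proves the claim.

Finally put $\tau$ in normal form with $\tau^{12}=s$. By (2.3),
$$\Box|\beta_t|^2\le-s\big(|\partial_{\bar1}\beta_{\bar2}|^2+|\partial_{\bar2}\beta_{\bar1}|^2\big)\le-s^3/2.\qquad∎$$

**Proposition 2.4.** *For every $\varepsilon>0$, the class of $\hat\omega_{t_0}$ contains a Kähler form $\omega_\varepsilon$ with $|\tau|_{\omega_\varepsilon}\le\varepsilon$ on $X$.*

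*Proof.* By (2.2) and Lemmas 2.1 and 2.3,
$$\Box\big(|\beta_t|^2+tH^3/2N^3\big)\le0.$$
Run the flow with $(\lambda\tau,\lambda\beta_0)$ in place of $(\tau,\beta_0)$. At time $t_0$, the maximum principle gives $H\le C\lambda^{2/3}$, with $C$ independent of $\lambda$. The singular values of $\tau$ are then at most $(1+C\lambda^{2/3})/\lambda$. Let $\lambda\to\infty$. ∎

**Theorem 2.5.** *The case $r\ge2$ does not occur.*

*Proof.* Let $\mu=(\eta_{\mathcal A}\wedge\bar\eta_{\mathcal A})^a$, a closed positive form, and let $d=\dim Z-2a\ge4$. On $Z\setminus S$, the product of $\mu$ with $d$ forms of type $(1,1)$ depends only on their restrictions to $\mathcal B\cap\mathcal T_Z$. By Lemma 1.3, there is a form $\omega'=\omega+i\partial\bar\partial\psi$ which vanishes on $\mathcal B\cap\mathcal T_Z$ outside a compact set $K\subset Z\setminus S$.

At a point of $K$, diagonalize $\omega_\varepsilon$ with respect to $\omega$ on $\mathcal B\cap\mathcal T_Z$, with eigenvalues $\lambda_1\le\dots\le\lambda_d$. Since $\tau\wedge\tau\ne0$ on $K$, the sum $\sum_{2\le i<j}|\tau^{ij}|^2$ has a uniform positive lower bound. Therefore $\lambda_2\lambda_3\le C\varepsilon^2$, and
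$$\int_Z\omega_\varepsilon^{d-1}\wedge\omega'\wedge\mu\le C\int_K\omega_\varepsilon^{d-1}\wedge\omega\wedge\mu\le C'\varepsilon^2\int_Z\omega_\varepsilon^{d-3}\wedge\omega^3\wedge\mu .$$
By Stokes' formula, the two outer integrals are positive and independent of $\varepsilon$. This is absurd. ∎

## §3 Case where $\tau$ has rank 2

Choose $Y_0\subset Z$ of minimal dimension among the Poisson subvarieties *for $\tau$* not contained in $S$. As before, $Y_0\setminus S$ is smooth.

Let $U$ be any connected finite étale cover of $Y_0\setminus S$; the statements below hold for all such covers. It extends to a finite map $Y\to Y_0$ with $Y$ normal. Put $\Sigma=Y\setminus U$ and $n=\dim Y$. Let $Y'\to Y$ be the functorial resolution. It is Kähler, and vector fields on $Y$ lift to it. The image $\mathcal F\subset\mathcal T_U$ of $\tau^\sharp$ is a regular foliation of rank 2 with trivial determinant. It extends to a singular foliation on $Y'$.

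We use three properties.

**(P1)** If $R\subsetneq Y$ is analytic and $R\cap U$ is a union of leaves, then $R\subset\Sigma$, by minimality. In particular, a meromorphic map on $Y$ which is constant on the leaves is constant.

**(P2)** The fibres of $Y_0\cap V\to S$ have dimension at least 2 everywhere, by semicontinuity, and each meets $S$ at most once. So $\Sigma$ has codimension at least 2. Hence plurisubharmonic (psh) functions on $U$ extend to $Y$ and are constant.

**(P3)** Choose a smooth $(2,0)$-form $\sigma$ on $U$ with $\iota_\tau\sigma=1$. Let $\kappa$ be a nondecreasing function of $\varrho$, equal to $0$ near $S$ and extended by $1$ outside a small neighbourhood of $S$. Put $\gamma=\kappa\,\sigma\wedge\beta$, a form with compact support in $U$. By Lemma 1.3, on every leaf,
$$d\gamma=\kappa\,\omega^2+\kappa'\,i\partial\varrho\wedge\bar\partial\varrho\wedge\omega\ \ge\ \kappa\,\omega^2.$$

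**Lemma 3.1.** *The foliation $\mathcal F$ is not induced by a meromorphic map.*

*Proof.* Otherwise, Stokes' formula on the compact surface which is the closure of a general leaf would contradict (P3). ∎

The next proof transfers Bott's vanishing argument for foliations by curves (compare [DPPT2, §3.1]) to a fibre product.

**Lemma 3.2.** *There is no meromorphic fibration of $Y$ by rational curves tangent to $\mathcal F$.*

*Proof.* Resolve such a fibration to $f:Y''\to B$, with $Y''$ smooth and general fibre $C\cong\mathbb P^1$. The foliation on $Y''$ is the preimage of a foliation by curves $\mathcal G$ on $B$. Its canonical bundle therefore has degree $-2$ on $C$. Over $U$, the symplectic form of the leaves is locally the restriction of a holomorphic 2-form, so it gives a nonzero section of this bundle. Hence $C$ meets the preimage of $\Sigma$, and some prime divisor $E$ lying over $\Sigma$ dominates $B$.

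Since $\mathcal B\cap\mathcal T_S=0$, the map $E\to S$ is constant along the lifts of the leaves of $\mathcal G$. By (P1), the image of the cycle $E\cap C$ in $S$ is independent of $C$. So the images of the general fibres pass through one point, and they lie in one leaf of $\mathcal B$. Thus $Y_0$ is tangent to $\mathcal B$, and the identities of Lemma 1.3 hold on $Y_0\cap V$.

The form $\gamma_1=\gamma+(1-\kappa)(-i\partial\varrho\wedge\omega)$ is smooth on $Y$, and $\iota_\tau\gamma_1=\beta$ on $U$. So $\Theta=\omega^2-\bar\partial\gamma_1$ is killed by $\iota_\tau$. It therefore lies in the ideal generated by the conormal bundle of $\mathcal F$, which has rank $q=n-2$.

Let $W$ be the main component of the $(q+1)$-fold fibre product of $Y''$ over $B$, with projections $p_0,\dots,p_q$ to $Y$. It has dimension $2q+2$. At a general point, the pull-backs by the $p_j$ of the conormal bundle all equal the pull-back of the conormal bundle of $\mathcal G$. Hence $\bigwedge_jp_j^*\Theta=0$, and Stokes' formula gives
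$$\int_Wp_0^*\omega^2\wedge\dots\wedge p_q^*\omega^2=0.$$

But the integrand is nonnegative, and it is positive at a general point. Indeed, let $b_0,\dots,b_q$ be coordinates on $B$, and $w_j$ a fibre coordinate on the $j$-th factor. The pair $(b_j,w_j)$ factors through $p_j$, and these pairs together form coordinates on $W$. ∎

**Lemma 3.3.** *The bundle $\mathcal F$ has no flat Hermitian metric whose local flat sections commute.*

*Proof.* Such sections define germs $e_y:(\mathcal F_y,0)\to(U,y)$. We claim that these extend to maps into $Y$ on balls of a radius independent of $y\in U$.

Embed a neighbourhood $\Omega$ of a point of $Y$ by functions $z_i$. Let $u_j(y)$ be the supremum of $|\xi^jz_i(y)|$ over all $i$ and all unit flat sections $\xi$ near $y$. This function is psh on $\Omega\setminus\Sigma$, so it extends to $\Omega$.

By (P2), after shrinking $\Omega$, there is a finite map from $\Omega$ onto $\Delta^{n-2}\times\mathbb B^2$ sending $\Sigma$ into $\Delta^{n-2}\times\frac12\mathbb B^2$. The maximum principle on the two-dimensional slices bounds $u_j$, on a smaller neighbourhood, by its maximum on a fixed compact subset of $\Omega\setminus\Sigma$. There, Cauchy's estimates give $u_j\le j!\,C^j$. So the Taylor series of the $z_i\circ e_y$ converge on a uniform ball. The claim follows by compactness of $Y$.

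Off the proper analytic subset $e_y^{-1}(\Sigma)$, the map $e_y$ is locally some $e_{y'}$ composed with an isometry. It therefore continues to an entire map $e:\mathbb C^2\to Y$. Choose $y$ with $\kappa(y)>0$, and put $I(R)=\int_{|z|<R}\kappa\circ e$. On the support of $\kappa$, the flat metric is comparable to $\omega|_{\mathcal F}$, and $|\gamma|\le C\kappa$. So (P3) and Stokes' formula give $I\le CI'$. Thus $I$ grows exponentially, whereas $I(R)=O(R^4)$. ∎

We now use the theory of Fujiki [F] and Lieberman [L]. The vector fields on $Y'$ killed by all holomorphic 1-forms form the Lie algebra of a linear algebraic group acting meromorphically. Its connected commutative algebraic subgroups have fixed points, constructible orbits and meromorphic quotients.

**Lemma 3.4.** *We have $H^0(U,\mathcal F)=0$.*

*Proof.* A section $\xi\ne0$ extends to $Y$ and lifts to $Y'$. Suppose first that all holomorphic 1-forms on $Y'$ kill $\xi$. Let $\Gamma$ be the Zariski closure of its flow, and $\mathfrak g$ the Lie algebra of $\Gamma$. This connected commutative linear group preserves $\mathcal F$, and it acts on $Y$ by Blanchard's lemma.

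At a fixed point in $Y'$, the group $\Gamma$ acts algebraically on jets of functions. The local first integrals of $\mathcal B$ are killed by $\xi$, hence by $\mathfrak g$. So the orbits are tangent to $\mathcal B$, and their closures in $Y$ meet $\Sigma$ in finite sets.

Inside a nontrivial orbit closure, take an irreducible invariant subvariety $C$ of least positive dimension. Either $C$ is fixed pointwise, or it is the closure of an orbit with finite boundary. In the second case $C$ is a curve, by Hartogs' theorem, since orbits are affine. Moreover, $\xi$ does not vanish on that orbit. In both cases we find $y\in U$ with $\mathfrak g\cdot y\subset\mathcal F_y$.

Since $\mathfrak g$ preserves $\mathcal F$, the rank of $\mathfrak g\to\mathcal T_U/\mathcal F$ is constant along the leaves. By (P1) it is constant on $U$, hence zero. The orbits of a one-dimensional algebraic subgroup of $\Gamma$ now contradict Lemma 3.2.

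Suppose next that $\eta(\xi)=1$ for some holomorphic 1-form $\eta$ on $Y'$. Then $\xi$ and $\xi'=\tau^\sharp\eta$ form a frame of $\mathcal F$. All holomorphic 1-forms on $Y'$ are closed, so they kill $[\xi,\xi']$. By the first case $[\xi,\xi']=0$, which contradicts Lemma 3.3. ∎

**Proposition 3.5.** *The bundle $\mathcal F$ is not Hermitian flat, and no Hermitian flat line bundle maps nontrivially to it.*

*Proof.* The torsion of a flat holomorphic connection on $\mathcal F$ is a section of $\operatorname{Hom}(\wedge^2\mathcal F,\mathcal F)=\mathcal F$. It vanishes by Lemma 3.4, so Lemma 3.3 gives the first assertion.

By Lemma 3.4, $\tau^\sharp\eta=0$ for all $\eta\in H^0(Y',\Omega^1_{Y'})$. So the Albanese map is constant on the leaves, and $b_1(Y')=0$ by (P1). The divisors in $Y'\setminus U$ are exceptional, so their classes are linearly independent. Hence $b_1(U)=0$. A Hermitian flat line bundle thus becomes trivial on a finite étale cover, to which Lemma 3.4 applies. ∎

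We conclude with four known results.

* **(a)** If a foliation on a compact Kähler manifold is not induced by a meromorphic map, then $\mathcal O(1)$ is pseudoeffective on a resolution of its projectivized cotangent sheaf, up to divisors lying over a set of codimension two [O, Theorem 1.4].
* **(b)** A foliation by curves on a compact Kähler manifold whose canonical bundle is not pseudoeffective is a meromorphic fibration by rational curves ([Br], [CP2, Corollary 1.5]).
* **(c)** Let $f$ be a projective submersion, and $L$ a line bundle with a positively curved singular metric whose multiplier ideal is trivial over a dense Zariski open subset of the base. Then $f_*(K_f\otimes L)$ has a positively curved singular Hermitian metric [PT, Theorem 3.3.5].
* **(d)** A positively curved singular Hermitian metric on a vector bundle is smooth and flat if its determinant is flat [CP1, Theorem 5.2].

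The use of (c) and (d) below follows the proof in [CCP] of a theorem of Höring and Peternell.

**Theorem 3.6.** *The case $r=1$ does not occur.*

*Proof.* Let $\mathbb P\to U$ be the bundle of lines in $\mathcal F$. By Lemma 3.1 and (a), $\mathcal O_{\mathbb P}(1)$ has a positively curved singular metric. Equivalently, there is a psh function $u\not\equiv-\infty$ on the total space of $\mathcal F$ with $u(\lambda\xi)=u(\xi)+\log|\lambda|$.

A horizontal prime divisor of degree $d$ in $\mathbb P$ is defined by a section $s$ of $S^d\mathcal F^*\otimes\Lambda$, for a line bundle $\Lambda$ on $U$. This line bundle has a psh weight $\phi$:

* If $d\ge2$, take $\phi=\frac1{2d-2}\log|\operatorname{disc}s|$.
* If $d=1$, then $\ker s\cong\Lambda^{-1}$ is a foliation by curves. It extends to $Y'$, because meromorphic functions extend across $\Sigma$. Apply (b) and Lemma 3.2.

Write the curvature current of $u$ as $\sum a_iD_i+R$. Here the $D_i$ are the horizontal divisors of its Siu decomposition, of degrees $d_i$, and $R$ has degree $b\ge0$ on the fibres. For $0\le c_i\le a_i$, subtracting $c_i(\log|s_i|-\phi_i)$ from $u$ leaves it psh. So we may lower finitely many $a_i$ at will, and then rescale to degree one.

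*Case 1: $b>0$ or $\sum d_i\ge4$.* For small $c>0$ we have $b+\sum d_i\min(a_i,c)>3c$. Lower to $c$ each $a_i$ exceeding $c$, and rescale. Then all $a_i<1/3$. The analytic set where the Lelong number is at least $1/3$ does not dominate $U$. By Skoda's lemma, (c) applies to $\mathcal O_{\mathbb P}(3)$.

The direct image is $\mathcal F^*$, since $\det\mathcal F$ is trivial. The weight of the determinant metric is a psh function on $U$, hence constant. By (d), $\mathcal F$ is Hermitian flat, contrary to Proposition 3.5.

*Case 2: $b=0$ and $d=\sum d_i\le3$.* Lower the $a_i$ to a common value and rescale. Then locally $u=\frac1d(\log|s|+\psi)$, where $s$ is an equation of $\sum D_i$ with values in a line bundle $\Lambda$, and $\psi$ is a psh weight on $\Lambda^{-1}$. Take the weight $\phi$ on $\Lambda$ as above. The function $\phi+\psi$ is psh on $U$, hence constant, so $\phi$ is pluriharmonic.

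If $d=1$, then $\Lambda^{-1}\subset\mathcal F$ is Hermitian flat. If $d\ge2$, the discriminant has no zero. After a finite étale cover, we then have $\mathcal F=\mathcal L\oplus\mathcal L^{-1}$. Both summands have psh weights, by the argument for divisors of degree one, so they are Hermitian flat. Either conclusion contradicts Proposition 3.5. ∎

Theorems 2.5 and 3.6 prove Proposition 1.2, and hence Theorem 0.1.

## §4 Case where $X$ is singular

Let $(X,\pi)$ be as in Theorem 0.3, and $S$ its finite set of zeros. Let $\omega$ be a Kähler form with local potentials $\varphi_i$, where $\varphi_i-\varphi_j=f_{ij}+\bar f_{ij}$ and the $f_{ij}$ are holomorphic. The forms $\beta_i=\iota_\pi(-i\partial\varphi_i\wedge\omega)$ are local primitives of $\alpha=\iota_\pi(\omega^2)$.

We have $\beta_i-\beta_j=\bar\partial h_{ij}$, where $h_{ij}$ is a constant multiple of the derivative of $\varphi_j$ along the Hamiltonian field of $f_{ij}$. The function $h_{ij}+h_{jk}+h_{ki}$ is a multiple of $\{f_{jk},f_{ki}\}$, so it is holomorphic. These functions define a class $[\alpha]\in H^2(X,\mathcal O_X)$.

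**Proposition 4.1.** *The class $[\alpha]$ is nonzero.*

*Proof.* Suppose it is zero. After refining the covering, a partition of unity gives smooth functions $h_i$ such that the $\beta_i-\bar\partial h_i$ glue to a form $\beta$. We may assume that each point of $S$ lies in a single open set, whose potential is comparable to the squared distance to that point. Then $h_i=0$ near $S$.

So the conclusions of Lemma 1.3 hold with $\tau=\pi$, the fibres of $V\to S$ being whole neighbourhoods of the points of $S$. Section 3 does not otherwise use the smoothness of $X$. Its two steps showing tangency to $\mathcal B$ are unnecessary here, since $S$ is finite. Applied with $Z=X$, it gives a contradiction. ∎

*Proof of Theorem 0.3.* Proposition 4.1 gives (1).

Suppose that $X$ has rational singularities. Then the pull-back of $\alpha$ to a Kähler resolution is $\bar\partial$-cohomologous to $\bar\eta$, for a holomorphic 2-form $\eta\neq0$. With $N=\dim X$ and a universal constant $c$,
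$$0<\int\eta\wedge\bar\eta\wedge\omega^{N-2}=\int\eta\wedge\alpha\wedge\omega^{N-2}=c\int\langle\pi,\eta\rangle\,\omega^N .$$
The function $\langle\pi,\eta\rangle$ is holomorphic on $X_{\rm reg}$, hence constant. This gives (2).

Suppose that $X$ is a projective klt threefold. Its singular locus is a union of Poisson subvarieties of dimension at most one. It therefore consists of zeros, and is finite. The canonical sheaf of the symplectic foliation $\mathcal F$ is trivial, generated by $\eta|_{\mathcal F}$. Since $\eta$ is holomorphic on every resolution, $\mathcal F$ has canonical singularities.

By the classification of Druel and Ou [DO, Theorem 1.1], there is a finite cover $\tilde X\to X$, étale over $X_{\rm reg}$, with one of two properties. Either $\tilde X$ is the product of a surface and a smooth curve, or the pull-back of $\mathcal F$ is freely generated by two vector fields $\xi_1,\xi_2$.

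The singularities of $\tilde X$ are isolated, so $\tilde X$ is smooth in the first case. In the second case, the 1-form $\iota_{\xi_1}\eta$ comes from the Albanese variety, because $\tilde X$ is klt. It takes a nonzero constant value on $\xi_2$. So the flow of $\xi_2$ has no fixed point, and $\tilde X$ has no isolated singular point. In both cases $\tilde X$ is a smooth projective threefold with a nowhere vanishing Poisson structure, and it belongs to the list of [D]. ∎

**Remark 4.2.** Let $A$ be an abelian surface and $C$ a hyperelliptic curve. The quotient of $A\times C$ by the product of $-1$ and the hyperelliptic involution has a Poisson structure vanishing exactly at its finitely many singular points. So the cover in (3) cannot be omitted.

## References

[Be] A. Beauville, *Holomorphic symplectic geometry: a problem list*, arXiv:1002.4321.

[Br] M. Brunella, *A positivity property for foliations on compact Kähler manifolds*, Internat. J. Math., 17, 2006.

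[CCP] F. Campana, J. Cao, M. Păun, *Subharmonicity of direct images and applications*, arXiv:1906.11317.

[CP1] J. Cao, M. Păun, *Kodaira dimension of algebraic fiber spaces over abelian varieties*, Invent. Math., 207, 2017.

[CP2] J. Cao, M. Păun, *Remarks on relative canonical bundles and algebraicity criteria for foliations in Kähler context*, arXiv:2502.02183.

[Ch] J. Chu, *$C^{2,\alpha}$ regularities and estimates for nonlinear elliptic and parabolic equations in geometry*, arXiv:1410.3354.

[D] S. Druel, *Structures de Poisson sur les variétés algébriques de dimension trois*, Bull. Soc. Math. France, 127, 1999.

[DO] S. Druel, W. Ou, *Codimension one foliations with numerically trivial canonical class on singular spaces II*, Int. Math. Res. Not., 2022.

[DPPT1] S. Druel, J. V. Pereira, B. Pym, F. Touzet, *A global Weinstein splitting theorem for holomorphic Poisson manifolds*, arXiv:2102.12641.

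[DPPT2] S. Druel, J. V. Pereira, B. Pym, F. Touzet, *Numerically flat foliations and holomorphic Poisson geometry*, arXiv:2411.08806.

[DPPT3] S. Druel, J. V. Pereira, B. Pym, F. Touzet, *Bondal's conjecture in dimension five*, arXiv:2606.03424.

[F] A. Fujiki, *On automorphism groups of compact Kähler manifolds*, Invent. Math., 44, 1978.

[GP] M. Gualtieri, B. Pym, *Poisson modules and degeneracy loci*, arXiv:1203.4293.

[L] D. Lieberman, *Compactness of the Chow scheme: applications to automorphisms and deformations of Kähler manifolds*, Lecture Notes in Math., 670, 1978.

[LPT] F. Loray, J. V. Pereira, F. Touzet, *Singular foliations with trivial canonical class*, Invent. Math., 213, 2018.

[O] W. Ou, *A characterization of uniruled compact Kähler manifolds*, arXiv:2501.18088.

[PT] M. Păun, S. Takayama, *Positivity of twisted relative pluricanonical bundles and their direct images*, J. Algebraic Geom., 27, 2018.

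[Po] A. Polishchuk, *Algebraic geometry of Poisson brackets*, J. Math. Sci., 84, 1997.

[TZ] G. Tian, Z. Zhang, *On the Kähler–Ricci flow on projective manifolds of general type*, Chinese Ann. Math. Ser. B, 27, 2006.

[T] F. Touzet, *Feuilletages holomorphes de codimension un dont la classe canonique est triviale*, Ann. Sci. Éc. Norm. Supér., 41, 2008.
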